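\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Large graphs of average degree at least $7/4$\\ are label-antimagic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph with $m$ edges is label-antimagic if every set of $m$ positive reals can be placed bijectively on its edges so that the sums at the vertices are distinct. For the labels $1,\dots,m$, Eccles proved that average degree $4182$ suffices, provided there is no isolated edge and at most one isolated vertex. He asked how far this bound can be lowered, and whether any constant suffices for arbitrary labels. Under the same proviso, we prove that every sufficiently large graph of average degree at least $7/4$ is label-antimagic, as is every sufficiently large graph with at most $m/3$ components. The constant $7/4$ cannot be lowered below $10/7$. In particular, Eccles's second question has a positive answer, and all large connected graphs are label-antimagic. For large graphs of minimum degree at least two we can also allow arbitrary vertex weights, which proves a conjecture of Deng and Yu for all but finitely many graphs.
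\end{abstract}

\section{Introduction}\label{sec_intro}
Our graphs are finite and simple. Let $G$ be a graph with $m$ edges, and let $L$ be a set of $m$ positive reals, called \emph{labels}. Given a bijection $f:E(G)\to L$, the \emph{sum} at a vertex is the total of the labels on the edges containing it, and $f$ is an \emph{antimagic labelling} if no two vertices have the same sum. The graph is \emph{antimagic} if it has such a labelling for $L=\{1,\dots,m\}$, and \emph{label-antimagic} if it has one for every $L$. An isolated edge, or a pair of isolated vertices, rules out both properties.

The subject begins with the conjecture of Hartsfield and Ringel \cite{HR} that $K_2$ is the only connected graph which is not antimagic. The conjecture has been verified for regular graphs \cite{BBV,CLPZ,CLZ} and for trees with at most one vertex of degree two \cite{KLR,LWZ}. Alon, Kaplan, Lev, Roditty and Yuster \cite{AKLRY} proved it for graphs on $n$ vertices with minimum degree at least $C\log n$. Eccles \cite{Ecc} showed that average degree $4182$ is enough, connected or not, once the two obstacles above are excluded. Very recently Deng and Yu \cite{DY} showed that minimum degree seven is enough, even if an arbitrary weight is added to the sum at each vertex, and they conjectured the same for minimum degree three.

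Eccles ended his paper with two questions. The first asks for the least average degree which can replace $4182$. The second asks whether some constant average degree makes a graph label-antimagic. The arguments of \cite{Ecc} and \cite{DY} use the distribution of the labels in congruence classes, and much less is known for arbitrary labels. Matamala and Zamora \cite{MZ}, who use the name \emph{universal antimagic}, established the property for several families, including paths, cycles and graphs with a spanning $K_{p,q}$ for $p,q\ge3$. Mora and Tey \cite{MT} proved it for connected graphs with at least three edges in which every non-leaf is adjacent to a leaf.

Our main theorem answers the second question, and for large graphs it comes close to answering the first.

\begin{theorem}\label{thm_main}
There is a constant $m_0$ with the following property. Let $G$ be a graph with $m\ge m_0$ edges, no isolated edge and at most one isolated vertex. If $G$ has average degree at least $7/4$, or has at most $m/3$ components, then $G$ is label-antimagic.
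\end{theorem}

Even for the labels $1,\dots,m$, the constant $7/4$ cannot be replaced by anything less than $10/7$, nor $1/3$ by anything more than $2/5$; see Section \ref{sec_further}. We shall prove a slightly stronger statement, in which each vertex $v$ has a \emph{weight} $g(v)$ and its sum is $s_f(v)=g(v)+\sum_{e\ni v}f(e)$.

\begin{theorem}\label{thm_weighted}
Let $G$ have $n$ vertices, $m\ge m_0$ edges and $t$ components, with no isolated vertex or edge, and suppose that $n\le 8m/7$ or $t\le m/3$. Let $g:V(G)\to[0,\infty)$ vanish on the leaves. Then for every set $L$ of $m$ positive reals there is a bijection $f:E(G)\to L$ for which the sums $s_f(v)$ are distinct.
\end{theorem}

Theorem \ref{thm_main} follows by deleting the isolated vertex, if there is one, since it is the only vertex with sum zero.

\begin{corollary}\label{cor_main}
\begin{enumerate}[(a)]
\item There is a constant $d_l$ such that every graph with average degree at least $d_l$, no isolated edge and at most one isolated vertex is label-antimagic.
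\item Every sufficiently large graph whose components all have at least three edges is label-antimagic.
\item Let $G$ be a sufficiently large graph of minimum degree at least two. For any real weights and any set of $|E(G)|$ real labels, some bijective labelling has distinct sums.
\end{enumerate}
\end{corollary}
\begin{proof}
A graph of average degree $d$ has at least $d^2/2$ edges, which gives (a), and (b) is immediate. For (c), add a constant $b$ to every label to make the labels positive, subtract $b\deg(v)$ from each weight $g(v)$, and then add a common constant to make the weights positive.
\end{proof}

Part (a) answers Eccles's second question, for graphs of every size. Part (b) says that for large graphs the statement of Hartsfield and Ringel holds for every set of labels, and that connectivity is needed only to exclude the components $K_1$, $K_2$ and $P_3$. Part (c) proves the conjecture of Deng and Yu for large graphs, with a lower minimum degree and with arbitrary labels. Stars show that it fails for minimum degree one.

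Call a vertex \emph{inner} if it is a non-leaf adjacent to a non-leaf. The remaining non-leaves are the centres of components which are stars. The proof splits according to the number of inner vertices. In Section \ref{sec_lemmas} we collect some tools, the main one being a way to couple two random labels so that their sum is well spread. In Section \ref{sec_round} we show that a suitable random labelling can be turned into a true labelling in which almost all sums are distinct, and in Section \ref{sec_frac} we construct such random labellings. In Sections \ref{sec_many} and \ref{sec_few} we remove the remaining coincidences, for graphs with many and with few inner vertices. This is done by exchanging labels with edges prepared in advance, in the spirit of the absorbing method \cite{RRS}. Section \ref{sec_further} contains open problems.

Two ideas are taken from \cite{Ecc}. One is a greedy rule which keeps partial sums distinct. The other is to keep different kinds of vertex apart by the residues of their sums, although for us residues come from a random homomorphism to a torus.

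\section{Preliminary Lemmas}\label{sec_lemmas}
We write $a\ll b$ to mean that $a$ is a positive constant, sufficiently small in terms of $b$ and the constants chosen before it. The number $m$ is always large in terms of all constants. An edge is \emph{pendant} if it contains a leaf, and \emph{inner} otherwise. When only some edges are labelled, the \emph{partial sum} at a vertex is its weight plus the labels present at it.

\subsection{Matchings and residues}
A \emph{fractional matching} of a hypergraph is a non-negative weighting $\tau$ of its edges with total weight at most $1$ at each vertex. We use the following theorem of Kahn \cite[Theorem 1.2]{Kahn}.

\begin{theorem}\label{thm_kahn}
For every $r$ and $\eps>0$ there is $\sigma>0$ with the following property. Let $\tau$ be a fractional matching of a hypergraph whose edges have size at most $r$. If the edges containing any two given vertices have total weight less than $\sigma$, then there is a matching with at least $(1-\eps)\sum_e\tau(e)$ edges.
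\end{theorem}

Let $\T=\R/\mathbb Z$. A \emph{box} in $\T^4$ is a product of four arcs. The next lemma is the random dilation argument familiar from work of Erd\H os \cite{Erd} on sum-free sets.

\begin{lemma}\label{lem_equi}
For every $r$ and $\gamma>0$ there is $N$ such that, for any finite sets $A_1,\dots,A_r\subset\R$ of size at least $N$, there is an additive homomorphism $\phi=(\phi_1,\dots,\phi_4):\R\to\T^4$ with the following property. For every $i$ and every box, the proportion of $A_i$ which $\phi$ maps into the box is within $\gamma$ of its volume.
\end{lemma}
\begin{proof}
Let $\phi_j(z)=\theta_jz \bmod 1$, where the $\theta_j$ are independent and uniform on $[0,\Theta]$. For non-zero $k\in\mathbb Z^4$ and $z\ne0$ we have $\E e^{2\pi\mathrm i k\cdot\phi(z)}\to0$ as $\Theta\to\infty$. So for large $\Theta$, the average of $e^{2\pi\mathrm i k\cdot\phi(a)}$ over $a\in A_i$ has mean square at most $2/N$. By the Erd\H os--Tur\'an--Koksma inequality, it suffices that boundedly many of these averages be small enough in terms of $\gamma$. Markov's inequality gives this for large $N$.
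\end{proof}

\subsection{Spreading the sum of two labels}
In this subsection $L$ is any set of $m$ reals. For a measure $\mu$ on $L^2$ put $\mu^+(z)=\sum_{x+y=z}\mu(x,y)$. We say that $\mu$ \emph{avoids} $R\subseteq\R$ if $\mu^+$ vanishes on $R$. A set $R$ is \emph{$\eta$-thin} (for $L$) if $|(a+L)\cap R|\le\eta m$ for every real $a$.

The first lemma transfers a coupling from the interval $[0,1]$ to $L$. Its counting step is the easy, ordered case of Pollard's inequality \cite{Pol}. Related couplings on the integers appear in transport proofs of discrete Pr\'ekopa--Leindler inequalities \cite{GRST}.

\begin{lemma}\label{lem_transfer}
Let $\lambda\ge1$, $r>0$ and $0\le\rho\le\rho'$. Suppose there is a random point $(q_1,q_2)\in[0,1]^2$ such that the average of the densities of $q_1$ and $q_2$ is at most $\lambda$, and the density of $q_1+q_2$ is at most $\rho$ on $[0,r]$ and at most $\rho'$ elsewhere. Then for every $\eps\in(0,1)$ there is $K$ such that the following holds for large $m$. For every set $S$ with $|S|\le rm$ there is a measure $\mu\le K/m^2$ on $L^2$, of mass $1-\eps$ and with both marginals at most $\lambda/m$, such that $\mu^+\le\rho/m$ on $S$ and $\mu^+\le\rho'/m$ elsewhere.
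\end{lemma}
\begin{proof}
Take $1/K\ll\theta\ll\eps$. As we may symmetrise $\mu$, it is enough to bound the average of its two marginals. By linear programming duality, the largest possible mass is the minimum of
\[
\Delta=\frac\lambda m\sum_{x}\alpha(x)+\frac\rho m\sum_{z\in S}\beta(z)+\frac{\rho'}m\sum_{z\notin S}\beta(z)+\frac K{m^2}\sum_{x,y}\gamma(x,y)
\]
over non-negative functions on $L$, $L+L$ and $L^2$ satisfying
\[
\tfrac12(\alpha(x)+\alpha(y))+\beta(x+y)+\gamma(x,y)\ge1\qquad(x,y\in L).
\]
We must show that $\Delta\ge1-\eps$, and may assume that $\Delta\le1$ and $\beta\le1$. Let $\alpha^*(q)$ be the $\lceil qm\rceil$th smallest value of $\alpha$. Let $\beta^*(u)$ be the $(\lfloor um\rfloor+1)$th largest value of $\beta$, taken to be $0$ if there is none and $1$ if $u<0$.

Fix $q_1,q_2\ge\theta$ and put $u=q_1+q_2-\theta$. Let $a_1<\dots<a_p$ be the $\lceil q_1m\rceil$ labels on which $\alpha$ is smallest, and define $b_1<\dots<b_{p'}$ similarly from $q_2$. For each $i\le\theta m/4$, the pairs $(a_j,b_k)$ with $\min(j,p'+1-k)=i$ form a chain in the product order, so they have $p+p'+1-2i$ different sums. At most $um$ numbers $z$ have $\beta(z)>\beta^*(u)$, so at least $\theta m/2$ pairs in the chain have $\beta(a_j+b_k)\le\beta^*(u)$. The chains are disjoint, so there are at least $\theta^2m^2/9$ such pairs in all, and one of them has $\gamma\le9/(K\theta^2)\le\theta$. Hence
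\[
\tfrac12(\alpha^*(q_1)+\alpha^*(q_2))+\beta^*(q_1+q_2-\theta)\ge1-\theta .
\]
For the random point, this holds with probability at least $1-2\lambda\theta$. The expectation of the left side is at most
\[
\lambda\int_0^1\alpha^*+\rho\int_0^r\beta^*+\rho'\int_r^\infty\beta^*+\rho'\theta\le\Delta+\rho'\theta,
\]
where the inequality uses $\rho\le\rho'$ and $|S|\le rm$. So $\Delta\ge(1-\theta)(1-2\lambda\theta)-\rho'\theta\ge1-\eps$.
\end{proof}

The second lemma makes the marginals exact.

\begin{lemma}\label{lem_fill}
Let $\pi_1,\pi_2\le C/m$ be probability distributions on $L$, and let $R$ be $\eta$-thin, where $C\eta\le1/4$. Let $\mu_0$ be a measure of mass $1-\eps$ which avoids $R$ and has marginals at most $\pi_1$ and $\pi_2$. Then there is a coupling $\mu$ of $\pi_1$ and $\pi_2$ which avoids $R$ and satisfies
\[
\frac{\mu_0}{1+2\eps}\le\mu\le\mu_0+4\,\pi_1\times\pi_2,\qquad \mu^+\le\mu_0^++\frac{4C\eps}m .
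\]
\end{lemma}
\begin{proof}
Write the marginals of $\mu_0$ as $\pi_i-\nu_i$. The measure $\nu_1\times\pi_2+\pi_1\times\nu_2$ has marginals $\nu_i+\eps\pi_i$. Remove from it the pairs with sum in $R$, and call the result $\sigma_1$. Let $\nu_i'$ be the marginals of the part removed. Every translate of $R$ has $\pi_i$-measure at most $1/4$. Hence the $\nu_i'$ have mass at most $\eps/2$, and if $\nu_i\le c\pi_i$ for both $i$ then $\nu_i'\le c\pi_i/2$.

Repeat the construction with $\nu_i'$ in place of $\nu_i$ to get $\sigma_2$, and so on. The sum $\sigma=\sigma_1+\sigma_2+\cdots$ has marginals $\nu_i+\theta\pi_i$ for some $\theta\in[0,2\eps]$. Also $\sigma\le4\pi_1\times\pi_2$ and $\sigma^+\le4C\eps/m$. Take $\mu=(\mu_0+\sigma)/(1+\theta)$.
\end{proof}

We need three particular couplings, which we call types 1, 2 and 3. Their parameters are, respectively,
\[
(\rho,\rho')=(0.51,\,0.51),\qquad(0.33,\,1.7),\qquad(0,\,2.6).
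\]

\begin{lemma}\label{lem_types}
For every $C\ge1$ there are $\eta>0$ and $K$ such that the following holds for large $m$. Let $R$ be $\eta$-thin. In each of the following cases there is a probability distribution $\mu\le K/m^2$ on $L^2$ which avoids $R$ and has $\mu^+\le\rho/m$ on $S$ and $\mu^+\le\rho'/m$ elsewhere.
\begin{enumerate}[(a)]
\item The type is $1$ or $2$, and $|S|\le m$. The marginals of $\mu$ may be any prescribed distributions $\pi_1,\pi_2\le C/m$ within total variation distance $\eta$ of uniform.
\item The type is $3$, and $|S|\le1.025m$. The marginals are at most $1.3/m$, and are supported on any prescribed set of at least $(1-\eta)m$ labels.
\end{enumerate}
\end{lemma}
\begin{proof}
Define the \emph{folded pair} on $[u,1]$ as follows. Cut $[u,1]$ into four equal blocks, choose $q_1$ uniformly, and if it lies in the $i$th block let $q_2$ be its translate in the $(5-i)$th block. Then $q_2$ is uniform too, and $q_1+q_2$ is uniform on the interval of length $(1-u)/2$ centred at $1+u$. Let $\xi$ be uniform on $[0,1]$. We apply Lemma \ref{lem_transfer} to the following points.
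\begin{itemize}
\item For type 1, take $(\xi,\xi)$. Here $\lambda=r=1$, and the sum has density $1/2$.
\item For type 2, take $(\xi/5,4\xi/5)$ with probability $0.32$, the folded pair on $[0.2,1]$ with probability $0.64$, and $q_1=q_2=0.8+\xi/5$ with probability $0.04$. Again $\lambda=r=1$. The sum has density $0.32$ on $[0,1]$ and at most $1.6$ elsewhere.
\item For type 3, take the folded pair on $[0.22,1]$. Here $\lambda=1/0.78$ and $r=1.025$. The sum has density $0$ below $r$ and at most $1/0.39$ elsewhere.
\end{itemize}
For (a), use $\eps=1/(800C)$. Multiply the resulting measure by the factor $\min(1,m\pi_1(x))\min(1,m\pi_2(y))$, and delete the pairs with sum in $R$. For small $\eta$ this loses mass at most $\eps$. Lemma \ref{lem_fill} then gives the right marginals, and adds at most $0.01/m$ to $\mu^+$.

For (b), use $\eps=0.005$. Delete the pairs with sum in $R$ or with a label outside the prescribed set. For small $\eta$ the mass is still at least $0.99$, and we normalise.
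\end{proof}

\section{Reduction to a fractional problem}\label{sec_round}
Let $H$ be a graph with non-negative weights $g$. A leaf is \emph{plain} if its weight is zero, and \emph{weighted} otherwise. We call $H$ \emph{admissible} if it has no isolated vertex or edge, and its weighted leaves have distinct weights.

Let $L$ be a set of $m\ge|E(H)|$ labels. A \emph{$C$-fractional labelling} of $H$ is a random map $X:E(H)\to L$, not necessarily injective, together with a spanning forest $F$ of $H$ without isolated vertices, such that the following hold.
\begin{enumerate}[(F1)]
\item The labels of the edges outside $F$ are independent and uniform.
\item If $U$ induces a connected subgraph of $F$, and $A$ is the set of edges of $H$ meeting $U$, then $X|_A$ takes each value with probability at most $(C/m)^{|A|}$.
\item $\sum_e\Prob(X(e)=x)\le1$ for every $x\in L$.
\item $\sum_v\Prob(s_X(v)=z)\le1$ for every $z\in\R$.
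\end{enumerate}

\begin{lemma}\label{lem_round}
Let $C,\gamma>0$ and let $m$ be large. If $H$ is admissible and has a $C$-fractional labelling $X$, then there are an injection $f:E(H)\to L$ and a set $B$ of at most $\gamma m$ vertices such that the sums $s_f(v)$ for $v\notin B$ are distinct, and each of them satisfies $\Prob(s_X(v)=s_f(v))>0$.
\end{lemma}
\begin{proof}
Implied constants depend on $C$ and $\gamma$. Put $D=\lceil8/\gamma\rceil$. Delete the vertices of degree more than $D$ in $H$. As $H$ has at most $2m$ vertices, deleting at most $2m/D$ more leaves components of $F$ with at most $D$ vertices each. We call these components \emph{pieces}. At most $\gamma m/2$ vertices have been deleted. An edge of $F$ meets at most one piece, and each piece shares edges of $H$ with $O(1)$ others.

\emph{Options.} An \emph{option} $o$ is a piece together with a labelling of the edges meeting it, taken by $X$ with probability $\mu(o)>0$. The \emph{numbers} of $o$ are its labels and its sums at those vertices of the piece which are not plain leaves. Each number is an affine function of the labels. Two of these functions have linearly independent linear parts, unless they are the sum at a weighted leaf and the label of its edge. In that case they differ by the weight of the leaf. So by (F2), the options with a repeated number have total $\mu$-weight $O(1)$, and we discard them. Since weighted leaves have distinct weights, (F2) also gives
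\begin{equation}\label{eq_two}
\sum\{\mu(o): a\text{ and }b\text{ are numbers of }o\}=O(1/m)\qquad\text{whenever }a\ne b.
\end{equation}

\emph{A random restriction.} Let $k$ be the number of edges outside $F$, and let $h$ be a uniformly random injection from these edges to $L$. Let $p(x)$ be the expected number of edges at plain leaves to which $X$ gives the label $x$, and define $p'(x)$ likewise for the other edges of $F$. By (F1) and (F3), $p(x)+p'(x)\le1-k/m$. Independently place each $x$ outside the image of $h$ in a set $P$ with probability $p(x)/(1-k/m)$, in a set $P'$ with probability $p'(x)/(1-k/m)$, and otherwise in neither.

We associate with an option the following \emph{resources} $\xi$, and with each resource an event $A_\xi$:
\begin{itemize}
\item $(x,P)$ for each label $x$ on an edge at a plain leaf, with the event $x\in P$;
\item $(x,P')$ for each label $x$ on another edge of $F$, with the event $x\in P'$;
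\item each sum $z$ among its numbers, with the event $z\notin P$.
\end{itemize}
Let $\mu(\xi)$ be the total weight of the options using $\xi$. Then $\mu(\xi)\le\Prob(A_\xi)$; for the third kind this is (F4). Put $\gamma'=\gamma/(7D)$. At most $3m$ resources have $\Prob(A_\xi)<\gamma'$. We discard the options using them, losing weight at most $3\gamma'm$.

An option is \emph{alive} if it agrees with $h$ outside $F$ and the events of all its resources hold. Put $\tau(o)=\mu(o)/\Prob(o\text{ is alive})$ if $o$ is alive, and $\tau(o)=0$ otherwise, so that $\E\tau(o)=\mu(o)$.

Conditioned on $O(1)$ values of $h$, the joint law of the places of $O(1)$ other labels is within $O(1/m)$ of the product of their unconditional laws. So an option with $b$ edges outside $F$ is alive with probability
\[
(1+O(1/m))\,m^{-b}\prod_\xi\Prob(A_\xi)=\Theta(m^{-b}).
\]
We draw three consequences. First, every resource imposes a non-trivial equation on the labels in $F$. So by (F2), whatever the outcome,
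\begin{equation}\label{eq_piece}
\text{the options of one piece using one resource have $\tau$-weight }O(1/m).
\end{equation}
Next, call two options \emph{distant} if their pieces are different and share no edge. Distant options satisfy $\E\tau(o)\tau(o')=O(\mu(o)\mu(o'))$. Finally, if distant options share a resource $\xi$ and no other number, then given $A_\xi$ they are alive independently, up to a factor $1+O(1/m)$.

\emph{Concentration.} Let $\tau(\xi)$ be the $\tau$-weight using $\xi$. It vanishes unless $A_\xi$ holds, and its mean given $A_\xi$ is at most $1$. Expand $\tau(\xi)^2$ as a sum over pairs of options. The pairs which are not distant contribute $O(\mu(\xi)/m)$ to the expectation, by \eqref{eq_piece}. So do the distant pairs sharing a second number, by \eqref{eq_two}. The other pairs are almost independent, and therefore
\[
\operatorname{Var}(\tau(\xi)\mid A_\xi)=O(\mu(\xi)/m).
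\]
Now consider the total $\tau$-weight of a piece, conditioned on the values of $h$ on the edges meeting it. By (F1) its mean is at most $1$. Its variance is $O(1/m)$, since options with no further common number are almost independent, and \eqref{eq_piece} bounds the other pairs. As $\sum_\xi\mu(\xi)=O(m)$, Chebyshev's inequality shows that the pieces and resources of $\tau$-weight more than $1+m^{-1/4}$ carry expected total weight $O(m^{1/2})$.

Let $\tau(\xi,\xi')$ be the weight using two different resources. By \eqref{eq_two} and \eqref{eq_piece},
\[
\E\sum_{\xi\ne\xi'}\tau(\xi,\xi')^2=\sum_o\mu(o)\,O(1/m)=O(1).
\]
So the pairs with $\tau(\xi,\xi')>m^{-1/2}$ also carry expected total weight $O(m^{1/2})$.

Delete the options using any of these overloaded pieces, resources or pairs, and divide $\tau$ by $1+m^{-1/4}$. Regard each remaining live option as a hyperedge consisting of its piece and its resources. For some outcome we obtain a fractional matching, with pair weights $o(1)$, whose total is at least the number of pieces minus $(3\gamma'+o(1))m$. By Theorem \ref{thm_kahn}, some matching covers all but $\gamma m/(2D)$ pieces.

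Define $f$ by $h$ and the options of this matching, and extend it to an injection arbitrarily. Let $B$ be the set of vertices outside the covered pieces. Outside $B$, the plain leaves have distinct sums in $P$, and the other vertices have distinct sums outside $P$.
\end{proof}

\section{Constructing fractional labellings}\label{sec_frac}
Independent uniform labels bound the sum in (F4) by $n/m$. We need to do better than this, and the couplings of Lemma \ref{lem_types} provide the gain.

\begin{lemma}\label{lem_frac}
For every $\delta\in(0,1)$ there are $\eta>0$ and $C$ such that the following holds for large $m$. Let $H$ be admissible, with $n$ vertices, $m$ edges and $t$ components, where $n\le(8/7+\eta)m$ or $t\le(1/3+\eta)m$. Suppose $H$ has at least $\delta m$ inner vertices and at most $\eta m$ weighted leaves. If $|L|=m$ and $R$ is $\eta$-thin, then $H$ has a $C$-fractional labelling in which no sum ever lies in $R$.
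\end{lemma}
\begin{proof}
Put $\kappa=\delta/1000$ and take $\eta\ll\delta$. Implied constants depend only on $\delta$. Let $F$ consist of a depth-first search tree of each component, and let $k$ be the number of edges outside $F$, so that $n-m=t-k$.

A \emph{junction} is a vertex of degree at least two in $F$, and a \emph{false leaf} is a leaf of $F$ which is not a leaf of $H$. Suppose there are $N$ junctions, $\ell$ leaves of $H$, $\ell'$ false leaves and $t_0$ star components, and put $N_1=N-t_0$. The number of inner vertices is $N_1+\ell'$. At each junction choose a \emph{pair} of edges of $F$, including an edge to another junction if there is one. A pendant edge of $H$ lying in no pair is \emph{spare}. Let $u$ be the number of spare edges. We claim that
\begin{equation}\label{eq_counts}
m-k\le2N+u+\ell',\qquad \ell'\le\min(2k,\,k+N_1),\qquad t-t_0\le(N_1+k)/2 .
\end{equation}
For the first, $F$ has $N-t+\ell+\ell'$ edges, and at most $N+t$ pendant edges lie in pairs. For the second, each false leaf meets an edge outside $F$. The leaves of a depth-first search tree other than its root are pairwise non-adjacent, and at most $t-t_0\le N_1$ roots are false leaves. For the third, a component which is not a star has two junctions, or a junction and an edge outside $F$.

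\emph{Choosing types.} We give each junction $v$ a type, with parameters $(\rho_v,\rho_v')$. Type 3 is allowed only for centres of star components with no weighted leaf. Each junction of type 3 must also be given its own \emph{partner}, which is a spare edge at a plain leaf anywhere in $H$. We show that the types can be chosen so that
\begin{equation}\label{eq_loads}
\ell+\ell'+\sum_v\rho_v\le(1-\kappa)m,\qquad \ell'+\sum_v\rho'_v\le(1-\kappa)m .
\end{equation}
Writing $\sigma=\sum_v(1-\rho_v)$, the first inequality says that $\sigma\ge t-k+\kappa m$. Begin with every junction of type 1. If the first inequality holds, then so does the second, and we are done. This is the case when $t>(1/3+\eta)m$, for then $n-m\le(1/7+\eta)m$ and $\sigma\ge0.49t>0.16m$. So assume that $t\le(1/3+\eta)m$.

By using type 3 as often as possible, and type 2 elsewhere, we can reach
\[
\sigma\ge0.67N+0.33\min(t_0,u)-\eta m .
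\]
If $u>t_0$, then by \eqref{eq_counts} the right side is at least
\[
t-k+k/2+0.17N_1-\eta m\ge t-k+0.17(N_1+\ell')-\eta m .
\]
If $u\le t_0$, it is at least
\begin{align*}
\frac{2N+u}3+\frac{N_1}{300}-\eta m&\ge t-k+\frac{2k-\ell'}3+\frac{N_1}{300}-2\eta m\\
&\ge t-k+\frac{N_1+\ell'}{900}-2\eta m,
\end{align*}
since $2k-\ell'\ge\max(0,\ell'-2N_1)$. Both bounds exceed $t-k+\kappa m$. So we may change the types one at a time, and stop as soon as $\sigma\ge t-k+\kappa m$. Every type has $\rho'\le2.6(1-\rho)$, so at that point
\[
\ell'+\sum_v\rho_v'\le2k+2.6(t-k+\kappa m+1)\le0.9m .
\]
This proves \eqref{eq_loads}.

\emph{Laws on the edges.} To the edge at a leaf $v$ of $H$ assign the uniform law on $\{x\in L:g(v)+x\notin R\}$. For plain leaves call this law $\pi_0$. To every inner edge of $F$ assign the same law $\pi_1$, chosen so that the laws on $F$ add up to $(m-k)/m$ at each label. The inner edges of $F$ cover the inner vertices, so there are at least $\delta m/2$ of them. Hence
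\[
(1-4\eta/\delta)/m\le\pi_1\le3/(\delta m).
\]

Label the edges outside $F$ independently and uniformly. Let $v$ be a false leaf, let $e$ be its edge in $F$, and fix another edge $e'$ at $v$. Condition on the labels of any further edges at $v$. Take the product of the uniform law for $e'$ and $\pi_1$ for $e$, and delete the pairs which put the sum at $v$ in $R$. Lemma \ref{lem_fill} turns this into a coupling under which the sum at $v$ avoids $R$ and takes each value with probability at most $(1+O(\eta))/m$. We replace the law assigned to $e$ by its conditional law in this coupling, given the label of $e'$. The new law has average $\pi_1$. It is at most $5\pi_1$, and it is at least $\pi_1/(1+2\eta)$ outside a translate of $R$, so it is within $O(\eta)$ of uniform.

Finally, replace the law of each partner by a probability distribution $\pi_2\le3\pi_0$, to be chosen below.

\emph{Laws at the junctions.} Condition on the labels outside $F$. We define a joint law for the edges of $F$ at a junction $v$. First label those outside its pair independently, with their assigned laws, and let $b$ be the resulting partial sum. Then label the pair by Lemma \ref{lem_types}, with the type of $v$, with $S=L-b$, and avoiding $R-b$. For types 1 and 2 the marginals are the assigned laws. For type 3 we require support in $L\setminus R$.

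Let $\nu$ be the average law of the edges in pairs of type 3. It depends continuously on $\pi_2$, and $\nu\le1.3\pi_0$. By Brouwer's theorem we can choose $\pi_2$ with $\pi_2=3\pi_0-2\nu$. Then the edges at plain leaves still have average law $\pi_0$.

An edge joining two junctions has law $\pi_1$ at both ends. So we can glue the joint laws along $F$: work outwards from a junction in each tree, and label the edges at each later junction conditionally on the one already labelled. This defines $X$, and no sum lies in $R$.

Conditions (F1) and (F3) hold by construction. For (F2), fix the labels outside $F$. If the connected set $U$ contains a junction, the law of the edges of $F$ meeting $U$ is the product of the joint laws at its junctions, divided by a factor $\pi_1\ge1/(2m)$ for each edge of $F$ joining two of them. This gives the required bound, which is clear if $U$ is a single leaf of $F$. Lastly, plain leaves contribute only to values in $L$, and weighted leaves contribute $O(\eta)$ to any value. So by \eqref{eq_loads} the sum in (F4) is at most $1-\kappa+O(\eta)$, both for $z\in L$ and for $z\notin L$.
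\end{proof}

In a star forest the leaves may use up all of $L$, so the centres have to avoid it.

\begin{lemma}\label{lem_stars}
There are $\eta>0$ and $C$ such that the following holds for large $m$. Let $H$ be an admissible star forest with only plain leaves, at most $m$ edges and $t\le0.384m$ components. Let $|L|=m$, let $S\supseteq L$ have size at most $1.025m$, and let $R$ be $\eta$-thin. Then $H$ has a $C$-fractional labelling in which the sum at a centre never lies in $S\cup R$.
\end{lemma}
\begin{proof}
Take $F=H$, and choose a pair of edges in each star. Label the other edges independently with a law $\pi\le5/m$. Then label each pair by Lemma \ref{lem_types}(b), with $S$ and $R$ translated by the partial sum at the centre. The expected number $\Lambda(x)$ of uses of $x$ on the pairs is at most $2.6t/m<1$. By Brouwer's theorem we may choose $\pi=(1-\Lambda)/(m-2t)$, which gives (F3). This in turn gives (F4) on $L$, while outside $L$ the sum in (F4) is at most $2.6t/m$. Conditions (F1) and (F2) are immediate.
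\end{proof}

\section{Labelling a graph with many inner vertices}\label{sec_many}
In this section we prove the following case of Theorem \ref{thm_weighted}.

\begin{lemma}\label{lem_many}
For every $\delta\in(0,1)$, the statement of Theorem \ref{thm_weighted} holds for all sufficiently large graphs with at least $\delta m$ inner vertices.
\end{lemma}

Fix $\eps\ll\eta\ll\delta$ with $1/\eps$ and $1/\eta$ integers. Implied constants depend only on $\delta$. Apply Lemma \ref{lem_equi} to $L$, with error $o(1)$, and let $\|\cdot\|$ denote the distance from $0$ in $\T$. We keep two sets of values in reserve:
\begin{equation}\label{eq_zones}
\begin{split}
R_1&=\{z:\|\phi_1(z)\|\le\eta\text{ or }\|\phi_2(z)\|\le\eta\},\\
R_2&=\{z:\|\phi_3(z)\|\le\eta\text{ or }\|\phi_4(z)\|\le\eta\}.
\end{split}
\end{equation}
Their union is $9\eta$-thin. Divide $\T$ into \emph{short arcs} of length $\eta$, and also into \emph{long arcs} of length $1/5$. A \emph{small box} is a product of four short arcs. An \emph{$i$-cell} is a product of short arcs in the two coordinates defining $R_i$ and long arcs in the other two. Choosing arcs one coordinate at a time gives the following.
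\begin{enumerate}
\item[$(*)$] For any reals $a,b$ and $i\in\{1,2\}$ there is a small box $Y$ such that $a+y$ and $b+y$ lie in $R_i\setminus R_{3-i}$ whenever $\phi(y)\in Y$. There is also an $i$-cell with this property.
\end{enumerate}

We shall prepare two families of edges, called \emph{keys}, whose labels can later be exchanged with others. The first family repairs the errors left by Lemma \ref{lem_round}, at the cost of spoiling the sums on a set $Z$. The second family repairs $Z$.

\subsection{Preparing the keys}
The inner edges contain a forest of $\nu$ non-trivial stars which covers the inner vertices. Put $j=\lceil\eps^2\nu\rceil$, and let $Z$ be the set of centres of the $j$ largest stars. The \emph{candidates} for family 1 are the edges of these stars, of which there are at least $\eps^2\delta m/2$. The candidates for family 2 are one edge from each of the other stars. Put $k_1=\lfloor\eps^3m\rfloor$. Put $k_2=0$ if $j=1$, and $k_2=\lfloor\eps\nu\rfloor$ otherwise. In the latter case $k_2\ge1/\eps$ and $j\le4\eps k_2$.

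The ends of a candidate outside $Z$ are its \emph{terminals}. No two candidates share a terminal. At each terminal fix another edge, the \emph{tuning edge}, and call its other end a \emph{helper}.

Select $2k_i$ candidates for family $i$ at random. Each candidate is selected with probability $O(\eps)$, even given that a particular other candidate is selected. So on average an $O(\eps)$ proportion of each selection has a helper which is a selected terminal, and the selected terminals have expected total degree $O(\eps m)$. By Markov's inequality we can retain $k_i$ candidates in family $i$ so that no retained helper is a retained terminal, and the retained terminals have total degree $O(\eps m)$. These candidates are the keys. From now on we consider only their terminals, tuning edges and helpers.

A \emph{profile} for a key of family $i$ consists of a small box for the key and an $i$-cell for each of its terminals. Assign the profiles as evenly as possible, so that each goes to at least $\eta^9k_i$ keys.

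Let $G_0$ consist of the edges meeting terminals, together with any edges which become isolated when these are removed. Then $G_0$ has $O(\eps m)$ edges, and it has no isolated edge. We label it one edge at a time, taking the keys last and the tuning edges just before them. The partial sum at a terminal just before its key is labelled is its \emph{offset}. Each label is chosen uniformly at random from the unused labels satisfying the following conditions.
\begin{enumerate}
\item The two new partial sums differ from the current partial sums at all the other vertices of $G_0$.
\item If the edge is neither a key nor a tuning edge, both new partial sums lie outside $R_1\cup R_2$.
\item For a tuning edge of family $i$, the offset $c$ differs from all earlier offsets, and $\phi(c)$ lies in the prescribed cell. The new partial sum at the helper lies outside $R_{3-i}$, and so does $c+y$ whenever $\phi(y)$ lies in the small box of the key.
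\item For a key, the label $y$ has $\phi(y)$ in the prescribed small box. For each offset $c$ of the key, $y-c$ differs from all earlier such differences.
\end{enumerate}
The conditions on residues hold for at least $(\eta^4-o(1))m$ labels; in condition 3 they leave volume at least $\eta^2(1/5-5\eta)^2$. The other conditions exclude $O(\eps m)$ labels. So there are always at least $\eta^4m/2$ choices.

At the end the partial sums on $V(G_0)$ are distinct, as one sees by applying condition 1 to the last edge meeting exactly one of two given vertices. Call a vertex \emph{finished} if all its edges lie in $G_0$. Let $Q_i$ be the set of sums at the finished terminals and helpers of family $i$ outside $Z$. By conditions 2--4, if a finished vertex outside $Z$ has its sum in $R_i$, then that sum belongs to $Q_i$. We next check that $Q_i$ blocks few exchanges.

\begin{lemma}\label{lem_block}
With positive probability the following holds for $i=1,2$. For every real $a$, at most $\eta^{10}k_i$ key labels $y$ of family $i$ have $a+y\in Q_i$. For every $x>0$, at most $\eta^{10}k_i$ offsets $c$ of family $i$ have $c+x\in Q_i$.
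\end{lemma}
\begin{proof}
Fix $i$ with $k=k_i>0$, so that $1/\eps\le k\le2\eps m$. Call the key labels and offsets of this family \emph{probes}, and the members of $Q_i$ \emph{targets}. There are at most $3k$ probes and $4k$ targets. Each is a constant plus the total label on a fixed set of edges, its \emph{support}. A probe and a target have equal supports only if they are an offset $c$ and the sum at a leaf of $G$. That sum is at most $c$, so it is never $c+x$, and we ignore such pairs.

For any other pair, the difference, target minus probe, is \emph{decided} by the last edge lying in exactly one of the two supports. The supports share at most one edge, except for the offset and sum at one terminal, whose difference is decided by the key. So a deciding edge is among the last two edges of some support, and there are at most $14k$ deciding edges. An edge lies in at most four supports, so it decides at most $16k$ pairs. At most eight of these have the same difference, because the key labels are distinct, as are the offsets and the targets.

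Suppose more than $\eta^{10}k$ pairs have the same difference $a$. After the first of them is decided, at least $\eta^{10}k/9$ later edges decide a pair with difference $a$. Given the past, each deciding edge does so with probability at most $32k/(\eta^4m)\le64\eps/\eta^4$. A union bound over the first pair and the set of later edges bounds the probability by
\[
12k^2\,2^{14k}\,(64\eps/\eta^4)^{\eta^{10}k/9}<1/2.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem_many}}
Fix a labelling of $G_0$ as in Lemma \ref{lem_block}. Let $H$ be the graph formed by the unlabelled edges, with the partial sums as weights. Its weighted leaves lie in $V(G_0)$, so $H$ is admissible and has $O(\eps m)$ of them. It has $m-O(\eps m)$ edges and at most $t+O(\eps m)$ components. An inner vertex of $G$ outside $V(G_0)$ is inner in $H$ unless it is adjacent to a weighted leaf, so $H$ has at least $\delta m/2$ inner vertices.

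Let $R$ consist of $R_1\cup R_2$ and the sums at the finished vertices. It is $10\eta$-thin for the set of unused labels. By Lemmas \ref{lem_frac} and \ref{lem_round}, we can complete the labelling so that, outside a set $B\subseteq V(H)$ of size $o(m)$, the vertices of $H$ have distinct sums which are not in $R$.

Call the vertices outside $B\cup Z$ \emph{settled}. We shall enlarge the settled set by exchanging labels, while keeping two properties. The settled vertices have distinct sums, and a settled sum in $R_i$ either lies in $Q_i$ or was created by an exchange with family $i$.

\emph{Exchanges.} Let $uv$ be an edge with label $x$, and put $a=s(u)-x$ and $b=s(v)-x$. An \emph{exchange with family $i$} swaps $x$ with the label $y$ of a key in that family. We use only a key at whose terminals no label has yet changed, and whose terminals avoid $u$, $v$ and one further prescribed vertex. The new sums are $a+y$ and $b+y$ at $u$ and $v$, and $c+x$ at a terminal with offset $c$. When $i=1$ we disregard the effect on $Z$.

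By $(*)$ there is a profile for which all the new sums lie in $R_i\setminus R_{3-i}$. We also require them to avoid $Q_i$, the sums created by earlier exchanges with family $i$, and one further prescribed number. Finally, we require each $c+x$ to differ from $a+y$ and $b+y$. Recall that the labels $y$ are distinct, as are the offsets $c$ and the differences $y-c$. So after $r$ exchanges with family $i$, Lemma \ref{lem_block} shows that all these requirements exclude at most $3\eta^{10}k_i+O(r+1)$ keys. The profile has at least $\eta^9k_i$ keys, so an exchange is available as long as $r\le\eta^{10}k_i$.

To \emph{repair} a path $uvu'$, make an exchange at $uv$, prescribing the vertex $u'$ and its current sum, and then an exchange at $vu'$, prescribing the vertex $u$. The first exchange may leave $u$ and $v$ with equal sums, but it separates $v$ from $u'$. So after the second, $u$, $v$, $u'$ and the terminals used have distinct sums, and no other settled vertex has any of these sums. We declare them all settled, except that when $i=1$ the vertices of $Z$ remain unsettled.

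\emph{Settling $B$.} Each vertex of $B$ lies on a path of length two in $H$. Repair these paths using family 1. This takes $o(m)$ exchanges, and settles every vertex outside $Z$. No label at a terminal of family 2 has changed.

\emph{Settling $Z$.} If $j\ge2$, repair a path of length two in $G$ through each vertex of $Z$, using family 2. This takes $2j\le\eta^{10}k_2$ exchanges, and settles every vertex.

If $j=1$, let $Z=\{z\}$. Then family 2 is empty, so no settled sum lies in $R_2$. As $z$ is inner, some edge $uv$ does not meet $z$. With $x,a,b$ as above, $a\ne b$ since $u$ and $v$ are settled. Make one more exchange with family 1 at $uv$, but now choose the third arc of the small box to contain $\phi_3(s(z)+x)$. Every key meets $z$, so the new sum $s(z)+x-y$ at $z$ lies in $R_2$. As before, $u$, $v$ and the terminal receive new, distinct sums in $R_1$, and the sum at the terminal is outside $R_2$. Excluding two more keys ensures that $s(z)+x-y$ differs from $a+y$ and $b+y$. All the sums are now distinct.\qed

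\section{Labelling a graph with few inner vertices}\label{sec_few}
When there are few inner vertices, we keep the sums at all non-leaves outside $L$. The leaves then need no attention, since their sums are distinct labels. Write $T(r)$ for the set of the $\lfloor r\rfloor$ largest labels. Since labels are positive and weights are non-negative, we have the following.
\begin{enumerate}
\item[$(**)$] If a non-leaf has an edge with label in $T(r)$, and its sum is not in $T(r)$, then its sum is not in $L$.
\end{enumerate}

\begin{lemma}\label{lem_few}
There is $\delta>0$ such that the statement of Theorem \ref{thm_weighted} holds for all sufficiently large graphs with $m\le2n$ and at most $\delta m$ inner vertices.
\end{lemma}
\begin{proof}
Any labelling of a star will do, so assume $G$ is not a star. Take $\delta\ll\eps\ll\eta\ll1$, with $1/\eta$ an integer. Put
\[
T_1=T(\eps^5m),\quad T_2=T(\eps^4m),\quad T_3=T(\eps^3m),\quad T_4=T(\sqrt\eps\,m).
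\]
Apply Lemma \ref{lem_equi} to these sets and $L$, and define $R_1$, $R_2$ and the short arcs as in Section \ref{sec_many}. Every component has at least three vertices, so either hypothesis of the theorem gives $t\le8m/21$.

Call a vertex \emph{rich} if it is adjacent to at least two leaves, and suppose there are $\nu$ rich vertices. Then $\nu\le t+\delta m\le0.4m$. There are at least $2(n-\delta m)/3$ leaves, and at most $\delta m$ of them have a neighbour which is not rich. So at least $m/4$ pendant edges meet rich vertices. Put $j=\lceil\eps^2\nu\rceil$, and let $Z$ consist of the $j$ rich vertices with the most pendant edges. Their number $M$ of pendant edges satisfies $M\ge\max(2j,\eps^2m/4)$. Put $Y=T(2j+\eps^3m)$. If $M'$ is the number of edges which are not pendant edges at rich vertices, then by the choice of $Z$,
\begin{equation}\label{eq_room}
M+M'\ge2j+\eps^2(m-2\nu)\ge|Y|.
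\end{equation}

If $j\ge2$, the \emph{terminals} are the $k=\lfloor\eps\nu\rfloor$ rich vertices outside $Z$ with the fewest pendant edges. They have at most $\eps m$ pendant edges in all, and $j\le4\eps k$. At each terminal choose two pendant edges, its \emph{key} and its \emph{tuning edge}. Assign to the terminals, as evenly as possible, pairs $(A,A')$ of short arcs. Writing $y$ for the label of the key, and $c$ for the sum at the terminal without $y$, we shall arrange that
\begin{equation}\label{eq_profile}
\phi_3(y)\in A,\qquad(\phi_4(y)+A')\cap[-\eta,\eta]=\emptyset,\qquad\phi_4(c)\in A'.
\end{equation}
The middle condition makes the last one compatible with $c+y\notin R_2$.

If $j=1$, there are no terminals and we omit Steps 1 and 2. In this case $\nu\le\eps^{-2}$, so there are at most $2\delta m$ non-leaves.

\emph{Step 1: star components centred at terminals.} Label these stars in turn from $L\setminus Y$, taking the key label from $T_4$ and labelling the tuning edge last. We require \eqref{eq_profile}, that the sum at the centre lie outside $R_1\cup R_2\cup T_4$, and that each of $c$, $y-c$ and $y+c$ differ from its values at the earlier stars. The conditions on residues leave at least $\eta|T_4|/2$ choices for the key and $\eta m/2$ for the tuning edge. The other conditions exclude $O(\eps m)$ and $O(\sqrt\eps\,m)$ labels respectively, so the choices can be made. By $(**)$ the sums at these centres lie outside $L$.

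\emph{Step 2: the other stars.} Let $H$ consist of the unlabelled star components whose centres are not in $Z$, and let $L'$ be the set of unused labels outside $Y$. Then $|L'|\ge(1-3\eps)m$, and $|L'|\ge|E(H)|$ by \eqref{eq_room}. Apply Lemmas \ref{lem_stars} and \ref{lem_round} to $H$ and $L'$, with $S=L$ and with $R$ consisting of $R_1\cup R_2$ and the sums at the centres from Step 1. All but at most $\delta m$ centres receive distinct sums outside $L\cup R$. Erase the labels on the exceptional stars.

\emph{Step 3: the remaining non-leaves outside $Z$.} Let $U$ be the set of these vertices, so that $|U|\le2\delta m$. Choose a pair of edges at each vertex of $U$, using the key and tuning edge at a terminal, and let $E'$ be the set of chosen edges. Give the smallest unused labels to the unlabelled edges which are neither in $E'$ nor pendant at $Z$. Exactly $M+|E'|$ labels remain. No label of $Y$ was used in Steps 1 and 2, so the remaining labels include $T_3$ and $T(2j+|E'|)$. Set aside $T(\min(2j,\delta m))$.

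Each edge lies in at most two pairs, so we can colour $E'$ with $1,2,3$ so that the two edges of each pair have different colours. Keys and tuning edges lie in only one pair, so we may give them colours $1$ and $3$ respectively. Label $E'$ in increasing order of colour, with the tuning edges last. An edge of colour $i$ receives an available label from $T_i$, subject to the following conditions.
\begin{enumerate}
\item The new partial sum at each end in $U$ differs from the current partial sums at the vertices of $U$ not on the edge.
\item If this is the last edge at some $v\in U$, then $s(v)\in R_1\setminus R_2$ and $s(v)\notin T_{i-1}$.
\item The conditions \eqref{eq_profile} hold, and each of $c$ and $y-c$ takes distinct values at the terminals in $U$.
\end{enumerate}
In condition 2, the vertex $v$ has an edge of smaller colour. So $i\ge2$, and $s(v)\notin L$ by $(**)$. The conditions on residues hold on a box of volume at least $\eta^4$, by $(*)$ or directly in the case of keys and tuning edges. The other conditions exclude $O(\delta m+\eps|T_i|)$ labels. So a label is always available. As before, condition 1 makes the sums on $U$ distinct, and they differ from those of Steps 1 and 2 because they lie in $R_1$. Thus the non-leaves outside $Z$ have distinct sums outside $L\cup R_2$.

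Suppose that $j=1$ and $Z=\{z\}$. Since $G$ is not a star, $U$ is non-empty, and some edge of $E'$ does not meet $z$. Permute the colours so that this edge has colour $3$, and label it last. If its label is $y$, the final sum at $z$ will be a known constant minus $y$. By excluding $O(\delta m)$ more values of $y$, we make it differ from the sums on $U$. The largest label was set aside and goes to an edge at $z$, so $s(z)\notin L$. This completes the proof when $j=1$.

\emph{Step 4: the set $Z$.} Let $j\ge2$. At least $2j$ of the remaining labels lie in $T(10j)$. Indeed, if $2j\le\delta m$ then $T(2j)$ was set aside, and otherwise $|E'|\le4\delta m<8j$. Put the remaining labels on the pendant edges at $Z$ so that each $z\in Z$ receives two labels from $T(10j)$.

Consider each $z\in Z$ in turn. Let $x$ be one of these two labels, and put $a=s(z)-x$. Swap $x$ with the key label $y$ of an unused terminal for which $-\phi_3(a)\in A$ and $-\phi_4(x)\in A'$. The new sums $a+y$ and $c+x$ lie in $R_2$. We require them to differ from each other, from the earlier sums created in this step, and from the members of $T(10j)$. The key labels are distinct, and each value of $c$ or of $y-c$ occurs at most twice. So at most $40j$ terminals are excluded, out of at least $\lfloor\eta^2k\rfloor>40j$. Both $z$ and the terminal now have a label from $T(10j)$, so by $(**)$ their sums lie outside $L$. At the end, all non-leaves have distinct sums outside $L$.
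\end{proof}

\subsection{Proof of Theorem \ref{thm_weighted}}
If $m>2n$, choose a spanning subgraph with exactly $2n$ edges which contains every pendant edge and at least two edges at every non-leaf. Label the other edges arbitrarily, and add their labels to the weights of their ends. The subgraph has the same leaves as $G$ and satisfies the hypotheses of the theorem. It is still large, as $n\ge\sqrt{2m}$. So we may assume that $m\le2n$. With $\delta$ as in Lemma \ref{lem_few}, one of Lemmas \ref{lem_many} and \ref{lem_few} now applies.\qed

\section{Further Work}\label{sec_further}
The limits to Theorem \ref{thm_main} come from a known example; see \cite[Theorem 1]{CLLLS}. Let $G$ consist of a star with $r$ edges and $t$ copies of $P_3$, with the labels $1,\dots,m$. Every label is the sum at a leaf, so in an antimagic labelling the centres of the paths have distinct sums greater than $m$. Comparing their total with that of the $2t$ largest labels gives
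\[
tm+t(t+1)/2\le2tm-t(2t-1),
\]
that is, $t\le2r+1$. Taking $t=2r+2$ gives graphs which are not antimagic, have $(2/5+o(1))m$ components, and have average degree tending to $10/7$. In particular, the threshold $\sqrt2$ conjectured in \cite{Ecc} is slightly too small.

\begin{question}
What is the infimum of those $d$ for which every sufficiently large graph with average degree at least $d$, no isolated edge and at most one isolated vertex is antimagic? Is the answer the same for label-antimagic graphs?
\end{question}

Both answers lie between $10/7$ and $7/4$. The constant $7/4$ is dictated by the fractional labellings of Section \ref{sec_frac}, and we have not optimised it.

Our method says nothing about small graphs, and we have not estimated $m_0$. So it leaves open the conjectures of Hartsfield and Ringel and of Deng and Yu for graphs with fewer than $m_0$ edges. Some restriction on size is needed in Corollary \ref{cor_main}(c), which fails for $C_4$ (see \cite{DY}), but we know of no exception to Corollary \ref{cor_main}(b).

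\begin{question}
Is every graph whose components all have at least three edges label-antimagic?
\end{question}

\begin{thebibliography}{99}
\bibitem{AKLRY} N. Alon, G. Kaplan, A. Lev, Y. Roditty and R. Yuster, Dense graphs are antimagic, \emph{J. Graph Theory} 47 (2004), 297--309.
\bibitem{BBV} K. B\'erczi, A. Bern\'ath and M. Vizer, Regular graphs are antimagic, \emph{Electron. J. Combin.} 22 (2015), P3.34.
\bibitem{CLPZ} F. Chang, Y.-C. Liang, Z. Pan and X. Zhu, Antimagic labeling of regular graphs, \emph{J. Graph Theory} 82 (2016), 339--349.
\bibitem{CLLLS} A. Chavez, P. Le, D. Lin, D. D.-F. Liu and M. Shurman, Antimagic labeling for unions of graphs with many three-paths, \emph{Discrete Math.} 346 (2023), 113356.
\bibitem{CLZ} D. W. Cranston, Y.-C. Liang and X. Zhu, Regular graphs of odd degree are antimagic, \emph{J. Graph Theory} 80 (2015), 28--33.
\bibitem{DY} K. Deng and X. Yu, Weighted antimagic labelings of graphs of minimum degree at least seven, arXiv:2612.08507.
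\bibitem{Ecc} T. Eccles, Graphs of large linear size are antimagic, \emph{J. Graph Theory} 81 (2016), 236--261; arXiv:1409.3659.
\bibitem{Erd} P. Erd\H os, Extremal problems in number theory, \emph{Proc. Sympos. Pure Math.} 8 (1965), 181--189.
\bibitem{GRST} N. Gozlan, C. Roberto, P.-M. Samson and P. Tetali, Transport proofs of some discrete variants of the Pr\'ekopa--Leindler inequality, arXiv:1905.04038.
\bibitem{HR} N. Hartsfield and G. Ringel, \emph{Pearls in Graph Theory}, Academic Press, 1990.
\bibitem{Kahn} J. Kahn, A linear programming perspective on the Frankl--R\"odl--Pippenger theorem, \emph{Random Structures Algorithms} 8 (1996), 149--157.
\bibitem{KLR} G. Kaplan, A. Lev and Y. Roditty, On zero-sum partitions and anti-magic trees, \emph{Discrete Math.} 309 (2009), 2010--2014.
\bibitem{LWZ} Y.-C. Liang, T.-L. Wong and X. Zhu, Anti-magic labeling of trees, \emph{Discrete Math.} 331 (2014), 9--14.
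\bibitem{MZ} M. Matamala and J. Zamora, Graphs admitting antimagic labeling for arbitrary sets of positive numbers, \emph{Discrete Appl. Math.} 281 (2020), 246--251.
\bibitem{MT} M. Mora and J. Tey, Antimagic and product antimagic graphs with pendant edges, arXiv:2405.05375.
\bibitem{Pol} J. M. Pollard, A generalisation of the theorem of Cauchy and Davenport, \emph{J. London Math. Soc.} (2) 8 (1974), 460--462.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.
\end{thebibliography}

\end{document}
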